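\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
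\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\title{Contraction of K3 tails in the KSBA moduli of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A family of surfaces of general type that acquires one of Arnold's fourteen exceptional unimodal singularities typically has a stable limit with a K3 tail. We show that, for every value of $K^2$, the loci of such tails in the KSBA moduli stack can be contracted one type at a time. Each contraction is again a proper Deligne--Mumford stack of surfaces, in which the singularity takes the place of the tail. The construction also applies in every dimension to the Brieskorn singularity whose exponents are the Sylvester numbers.
\end{abstract}

\maketitle

\section{Introduction}

The Deligne--Mumford space is one of many compactifications of $M_g$ whose points parametrize curves \cite{Smy13}. Its nearest neighbor is Schubert's space of pseudostable curves \cite{Sch91}, where cusps are allowed and elliptic tails are not. Hassett and Hyeon \cite{HH09} realized this space as the target of a divisorial contraction of $\overline{M}_g$, which is the first step of the Hassett--Keel program.

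For surfaces of general type, the role of $\overline{M}_g$ is played by the compactification of Koll\'ar, Shepherd-Barron, and Alexeev \cite{KSB88,Ale96,Kol23}. Its boundary contains close relatives of the divisor of elliptic tails. When a smooth surface degenerates to one with an exceptional unimodal singularity (Table~\ref{tbl:fourteen}), a weighted blow up replaces the singular point by a K3 surface attached along a rational curve. These \emph{K3 tails} are the compactified deformations of negative weight of Pinkham and Looijenga \cite{Pin74,Loo84}, and they sweep out boundary divisors in concrete moduli spaces \cite{GPSZ24}. One is led to ask whether these divisors can be contracted, and whether the result is a moduli space of surfaces. Our first theorem answers both questions. It combines Proposition~\ref{prop:fourteen} with Theorems~\ref{thm:stack} and \ref{thm:contraction}.

\begin{theorem}\label{thm:main1}
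Let $\Sigma_1,\ldots,\Sigma_{14}$ be the exceptional unimodal surface singularities, ordered by Milnor number, and let $\cM_0$ be the KSBA stack of stable surfaces with a fixed value of $K^2$. There exist proper Deligne--Mumford stacks and surjective morphisms
\[
\cM_0\xrightarrow{\ c_1\ }\cM_1\xrightarrow{\ c_2\ }\cdots\xrightarrow{\ c_{14}\ }\cM_{14}
\]
with the following properties.
\begin{enumerate}
\item $\cM_k$ is the moduli stack of $k$-stable surfaces (Definition~\ref{def:stable}). These have ample canonical class, are semi-log canonical away from points of types $\Sigma_1,\ldots,\Sigma_k$, and have no tails of these types.
\item $c_k$ contracts every tail of type $\Sigma_k$ to a point of type $\Sigma_k$. It is an isomorphism over the locus of surfaces without such points.
\item The fiber of $c_k$ over a surface with $s$ points of type $\Sigma_k$ has dimension $s(\mu-2)$, where $\mu$ is the Milnor number of $\Sigma_k$.
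\end{enumerate}
\end{theorem}

In particular, every $\cM_k$ contains the moduli stack of canonical models as an open substack. No smoothability is assumed, and the base of a family need not be reduced.

\begin{table}[ht]
\caption{The exceptional unimodal singularities, ordered by Milnor number (left block first). The Milnor number is the subscript.}
\label{tbl:fourteen}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c||c|c|c|}
\hline
$\Sigma$ & $f$ & weights; degree & $\Sigma$ & $f$ & weights; degree\\
\hline
$Q_{10}$ & $x^4+y^3+xz^2$ & $6,8,9;\ 24$ & $Q_{12}$ & $x^5+y^3+xz^2$ & $3,5,6;\ 15$\\
$Z_{11}$ & $x^5+xy^3+z^2$ & $6,8,15;\ 30$ & $S_{12}$ & $x^3y+y^2z+xz^2$ & $3,4,5;\ 13$\\
$Q_{11}$ & $x^3y+y^3+xz^2$ & $4,6,7;\ 18$ & $U_{12}$ & $x^4+y^3+z^3$ & $3,4,4;\ 12$\\
$S_{11}$ & $x^4+y^2z+xz^2$ & $4,5,6;\ 16$ & $E_{13}$ & $x^5y+y^3+z^2$ & $4,10,15;\ 30$\\
$E_{12}$ & $x^7+y^3+z^2$ & $6,14,21;\ 42$ & $Z_{13}$ & $x^6+xy^3+z^2$ & $3,5,9;\ 18$\\
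$Z_{12}$ & $x^4y+xy^3+z^2$ & $4,6,11;\ 22$ & $W_{13}$ & $x^4y+y^4+z^2$ & $3,4,8;\ 16$\\
$W_{12}$ & $x^5+y^4+z^2$ & $4,5,10;\ 20$ & $E_{14}$ & $x^8+y^3+z^2$ & $3,8,12;\ 24$\\
\hline
\end{tabular}
\end{table}

The argument is not specific to surfaces. Let $s_0=2$ and $s_{i+1}=s_0\cdots s_i+1$ be Sylvester's sequence $2,3,7,43,\ldots$. Using Proposition~\ref{prop:sylvester} in place of Proposition~\ref{prop:fourteen} gives our second result.

\begin{theorem}\label{thm:main2}
For every $n\geq2$, the KSBA stack of stable $n$-folds of fixed volume admits a surjective morphism to a proper Deligne--Mumford moduli stack of canonically polarized $n$-folds, which contracts Calabi--Yau tails to the non-log canonical singularities
\[
x_0^2+x_1^3+x_2^7+\cdots+x_n^{s_n}+(\text{terms of higher weight})=0.
\]
\end{theorem}

In \S\,\ref{sec:divisors} we show that none of these steps is vacuous. On the closure of the locus of smooth hypersurfaces of any large degree, each one contracts a divisor (Corollary~\ref{cor:hypersurfaces}).

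The proof has to deal with two difficulties. First, the boundary of the KSBA stack is not known, and a K3 tail can break into several components in a stable limit. We prove that a tail stays a tail under specialization once the simpler tails have been contracted (Proposition~\ref{prop:specialize}). Second, the contraction $\pi$ of a K3 tail has $R^1\pi_*\cO\neq0$, so the usual criterion for blowing down deformations \cite{Wah76} does not apply. Instead, we find equations for every deformation of a formal neighborhood of a tail (Proposition~\ref{prop:formal}).

\begin{remark}
Stable replacement by weighted blow ups is due to Hassett for plane curve singularities \cite{Has00}. Gallardo, Pearlstein, Schaffler, and Zhang \cite{GPSZ24} carried it out for eight of the fourteen singularities on surfaces with $K^2=1$, $p_g=2$, and $q=0$. They also showed that the rational map to a GIT quotient extends to a dense open subset of each resulting divisor. K3 tails on Kunev surfaces are studied in \cite{LSS26}. Exceptional unimodal singularities also govern walls in the birational geometry of moduli of K3 surfaces \cite{Loo84,LO18,ADL23}. The wall crossings for stable pairs in \cite{ABIP23} vary the coefficients of a boundary divisor, which is absent here. The Calabi--Yau varieties in Theorem~\ref{thm:main2} are those of Alexeev \cite{Ale25}.
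\end{remark}

\begin{remark}
The coarse spaces of the stacks $\cM_k$ are proper algebraic spaces. We do not prove that they are projective for $k\geq1$, and we do not identify them with log canonical models of $\cM_0$.
\end{remark}

\tableofcontents

\section{Preliminaries}

We work over $\C$ and fix a dimension $n\geq2$. Statements about a single variety hold, with the same proofs, over any algebraically closed extension of $\C$. Properties of fibers refer to geometric fibers. We write $R=\C[[t]]$, and \emph{base change} over $R$ means extracting a root of $t$. The letter $\Lambda$ denotes a complete noetherian local $\C$-algebra with maximal ideal $\fm$ and residue field $\C$.

\subsection{Stable varieties}

We follow \cite{Kol13} for singularities of pairs, and \cite[Chapters~2 and 11]{Kol23} for their use over $R$. A \emph{Koll\'ar family} is a flat proper morphism $\cX\to S$ whose fibers are connected, demi-normal, and of pure dimension $n$, with $\Q$-Cartier canonical class, such that all the sheaves $\omega_{\cX/S}^{[m]}$ are flat and commute with base change.

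Over $R$ we also need pairs. A \emph{one-parameter family} $(\cX,\cD)$ is a flat projective $R$-scheme with demi-normal fibers, together with an effective $\Q$-divisor $\cD$ such that $K_\cX+\cD$ is $\Q$-Cartier. We require that $\cD$ contain no component of the special fiber $X_0$ or of its double locus. The following facts are in \cite[Chapter~2 and Theorem~8.2]{Kol23}.

\begin{theorem}\label{thm:KSBA}
\leavevmode
\begin{enumerate}
\item Koll\'ar families of stable varieties with a fixed value of $K^n$ form a proper Deligne--Mumford stack $\cM_0$.
\item If the special fiber of a one-parameter family is a stable pair, then so is the generic fiber. An isomorphism between the generic fibers of two such families extends over $R$.
\item Let $S$ be a component of the conductor in the normalization of a one-parameter family $\cX$, and assume that $X_0$ is semi-log canonical near the image of $S$. Then the normalization of $S$, with the different, is a one-parameter family with semi-log canonical special fiber.
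\end{enumerate}
\end{theorem}

If $K_W+\Delta$ is $\Q$-Cartier, the \emph{index-one stack} of $(W,\Delta)$ is
\[
\Big[\Spec_W\bigoplus_{m\in\mathbb{Z}}\cO_W(\lfloor m(K_W+\Delta)\rfloor)\Big/\Gm\Big].
\]
Its charts are the local index-one covers. The index-one stack of a Koll\'ar family, defined by the sheaves $\omega^{[m]}_{\cX/S}$, is flat and commutes with base change \cite{AH11}.

\subsection{Hypersurface singularities and weighted blow ups}

\begin{definition}\label{def:type}
A \emph{type} $\Sigma$ is a polynomial $f\in\C[x_0,\ldots,x_n]$ with an isolated critical point at the origin, homogeneous of degree $d$ for integer weights $a_0,\ldots,a_n\geq2$, such that:
\begin{enumerate}
\item[(T1)] $d=a_0+\cdots+a_n+1$;
\item[(T2)] the Milnor algebra $\C[x]/(\partial_0f,\ldots,\partial_nf)$ vanishes in weight $d$.
\end{enumerate}
Two types are identified if the graded rings $A=\C[x]/(f)$ are isomorphic. A point of a variety is \emph{of type $\Sigma$} if its completed local ring is $\C[[x]]/(f+\text{terms of weight}>d)$.
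\end{definition}

The stack $\fE=[(\Spec A\setminus0)/\Gm]$ is smooth with trivial generic stabilizer, and $\omega_\fE=\cO(1)$ by (T1). We have
\begin{equation}\label{eq:vanishing}
H^0(\fE,\cO(m))=A_m,\qquad H^1(\fE,\cO(m))=0\ \text{ for $m=0$ and for $m\geq2$}.
\end{equation}
Indeed, $H^1$ always vanishes if $n\geq3$, and it is dual to $A_{1-m}$ if $n=2$.

Let $E=\Proj A$, and let $\Theta$ be the $\Q$-divisor for which $K_E+\Theta$ pulls back to $K_\fE$. Then $(E,\Theta)$ is a klt stable pair with log canonical ring $A$ and index-one stack $\fE$. So $(E,\Theta)$ determines the type. Its automorphism group is finite, and each automorphism comes from a graded automorphism of $\C[x]$ fixing $f$.

Let $\rho\colon Z\to X$ be the blow up of a point of type $\Sigma$ with weights $a_i$. Near its exceptional divisor $E$, the variety $Z$ is the coarse space of a smooth stack containing $\fE$ with normal bundle $\cO(-1)$. By (T1),
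\begin{equation}\label{eq:discrepancy}
K_Z+2E=\rho^*K_X .
\end{equation}
Thus the point is not log canonical. Since $(Z,E)$ is plt near $E$ and $K_Z+E$ is $\rho$-ample, $\rho$ is its log canonical modification. In particular, $\rho$ and $\Sigma$ depend only on the point.

\subsection{Deformations of negative weight}

Choose monomials $m_1,\ldots,m_N$ forming a basis of the part of the Milnor algebra of weight less than $d$, and let $k_j=d-\mathrm{wt}(m_j)$. For $\tau\in\C^N$ set
\[
f_\tau(y,w)=f(y)+\sum_{j=1}^N\tau_jw^{k_j}m_j(y),\qquad \deg y_i=a_i,\quad\deg w=1 .
\]
For $\tau\neq0$, let $Y_\tau=V(f_\tau)\subseteq\PP(a_0,\ldots,a_n,1)$. It depends only on $[\tau]\in\PP(k_1,\ldots,k_N)$, and $V(w)\cap Y_\tau=E$ is ample. The corresponding quotient stack $\fY_\tau$ is smooth along $\fE$, which has normal bundle $\cO(1)$. Hence $Y_\tau$ is normal, $Y_\tau\setminus E$ has isolated singularities, and $K_{Y_\tau}\sim0$. The next lemma is a form of Pinkham's theory \cite{Pin74}.

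\begin{lemma}\label{lem:normalform}
Let $\Gamma$ be the group of graded automorphisms of $\C[y,w]$ fixing $w$.
\begin{enumerate}
\item An element of $\Lambda[y,w]_d$ reducing to $f_\tau$ equals $\gamma(f_{\tilde\tau})$ for some $\gamma\in\Gamma(\Lambda)$ and some lift $\tilde\tau\in\Lambda^N$ of $\tau$.
\item The pair $(Y_\tau,E)$ determines $[\tau]$ up to finitely many choices.
\end{enumerate}
\end{lemma}

\begin{proof}
The differential at $(1,\tau)$ of the map $\Gamma\times\C^N\to\C[y,w]_d$, $(\gamma,\tau)\mapsto\gamma(f_\tau)$, is
\[
(h_i,c_j)\longmapsto\sum h_i\partial_if_\tau+\sum c_jw^{k_j}m_j,\qquad h_i\in\C[y,w]_{a_i}.
\]
Filtering by powers of $w$ replaces $f_\tau$ with $f$. The graded map is surjective by (T2). It is injective because the $m_j$ are independent in the Milnor algebra and the Koszul relations among the $\partial_if$ have weights $2d-a_i-a_j>d$. So the map is \'etale, and (1) follows.

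An isomorphism of pairs induces an isomorphism of the rings $\bigoplus_mH^0(\cO(mE))=\C[y,w]/(f_\tau)$ preserving $w$. This lifts to an element of $\Gamma$ carrying one equation to a multiple of the other, and the multiple is absorbed by rescaling $y$ and $\tau$. As \'etale maps have finite fibers, (2) follows.
\end{proof}

\begin{definition}
A sequence of distinct types $\Sigma_1,\ldots,\Sigma_r$ is \emph{admissible} if, for each $k$, every non-log canonical point of every $Y_\tau$ of type $\Sigma_k$ is of type $\Sigma_j$ for some $j<k$.
\end{definition}

\begin{proposition}\label{prop:fourteen}
The fourteen polynomials in Table~\ref{tbl:fourteen}, ordered by Milnor number, form an admissible sequence. For each of them $N=\mu-1$.
\end{proposition}

\begin{proof}
Condition (T1) is read from the table. The Milnor algebra is Gorenstein with socle in weight $3d-2\sum a_i=d+2$. It vanishes in weights $1$ and $2$, hence in weights $d+1$ and $d$. This gives (T2) and $N=\mu-1$.

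By rescaling $\tau$, a singular point of $Y_\tau\setminus E$ occurs arbitrarily close to the origin of the miniversal unfolding of $f$. So it has modality at most one. Its Milnor number is less than $\mu$, because the $\mu$-constant stratum is spanned by the basis monomials of weight at least $d$ \cite{Var82}. By Arnold's classification \cite{Arn76}, the point is a rational double point, a simple elliptic or cusp singularity, or an exceptional unimodal singularity. Only the last are not log canonical, and they are the points of the types in the table.
\end{proof}

The varieties in the next statement and their singularities are studied in \cite{Ale25}. We include a short proof of what we need.

\begin{proposition}\label{prop:sylvester}
The polynomial $f=x_0^{s_0}+\cdots+x_n^{s_n}$, with $d=s_0\cdots s_n$ and $a_i=d/s_i$, is an admissible sequence of length one.
\end{proposition}

\begin{proof}
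The identity $\sum1/s_i=1-1/d$ gives (T1) and shows that $a_i\equiv-1\pmod{s_i}$. The Milnor algebra has as a basis the monomials with exponents $e_i\leq s_i-2$. Such a monomial has weight congruent to $-e_i$ modulo $s_i$, which gives (T2).

We prove by induction on $n\geq0$ that $(\mathbb{A}^{n+1},V(f+g))$ is log canonical whenever $g$ is a nonzero combination of the basis monomials of weight less than $d$. The case $n=0$ is clear. Using primes for the data in dimension $n-1$, so that $d'=s_n-1$, write
\[
f+g=f'(x')+\sum_jt_j(x_n)\,m_j'(x').
\]
Near a hyperplane $x_n=c$ with some $t_j(c)\neq0$, the claim follows from induction and inversion of adjunction. If all $t_j(c)$ vanish, then only the point $(0,c)$ needs attention. Let $\delta=\min_j\ord_c(t_j)/k_j'$. Give $x_n-c$ weight $1$, and give $x_i$ weight $\delta a_i'$ for $i<n$. By the case already treated, the initial form of $f+g$ defines a log canonical pair away from $(0,c)$. By \cite[Proposition~8.14]{Kol97}, the log canonical threshold at this point is
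\[
\min\Big\{1,\ \frac{\delta(d'-1)+1}{\delta d'}\Big\}.
\]
So it is enough to see that $\delta\leq1$. A monomial $m_j'x_n^e$ of $g$ satisfies $e<k_j'+k_j'/d'$, so $e\leq k'_j$. This settles the case where $t_j\neq0$ for some $m_j'\neq1$. Otherwise the only nonzero $t_j$ is $x_n^{s_n}+g(x_n)$, with $g\neq0$ of degree at most $s_n-2$. This is not a power of a linear polynomial, so its order at $c$ is at most $s_n-1=k_j'$.
\end{proof}

\section{Tails and their contraction}

In \S\S\,\ref{sec:gluing}--\ref{sec:formal} we fix one type $\Sigma$.

\subsection{The gluing locus}\label{sec:gluing}

\begin{definition}\label{def:tail}
Let $X$ be proper and demi-normal, and let $D$ be a reduced divisor with $K_X+D$ $\Q$-Cartier. Let $Y$ be an irreducible component disjoint from $D$, and let $Z$ be the union of the other components. We call $Y$ a \emph{tail of type $\Sigma$} if:
\begin{enumerate}
\item[(a)] $(Y,Y\cap Z)\cong(Y_\tau,E)$ for some $\tau\neq0$;
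\item[(b)] near $E$, the variety $Z$ is normal and $K_Z+2E$ is Cartier, with trivial restriction to $E$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:gluing}
Let $T$ be $\Spec\C$ or $\Spec R$. Let $W$ be demi-normal, flat and of finite type over $T$, with $K_W$ $\Q$-Cartier. Let $S_1\neq S_2$ be components of the conductor in the normalization of $W$ with the same image $S\subseteq W$. Assume that the normalization of $S_1$, with the different, is $(E,\Theta)\times T$. Then, near $S$, the index-one stack of $W$ consists of two branches, smooth over $T$, meeting transversally along $\fE\times T$.
\end{lemma}

\begin{proof}
Since $K_W$ is $\Q$-Cartier, the gluing preserves the different. So the hypothesis holds for $S_2$ as well. By inversion of adjunction, the normalization of $W$ with its conductor is plt near $S_i$. In particular, $S_i$ is normal and meets no other component of the conductor.

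Let $(W',S')$ be a local index-one cover of this plt pair at a point of $S_i$. It is plt, so $W'$ is Cohen--Macaulay and $S'$ is normal. The residue of a generator of $\omega_{W'}(S')$ generates $\omega_{S'}$ and is an eigenvector for a faithful character of the covering group. Thus $S'$ is a chart of the index-one stack $\fE\times T$ of $(E,\Theta)\times T$, and it is regular.

We claim that $W'$ is regular along $S'$. The ideal of $S'$ is locally isomorphic to $\omega_{W'}$. At a closed point, lift a regular system of parameters of $S'$ to a regular sequence on $W'$. The quotient is a one-dimensional Cohen--Macaulay local ring $Q$ whose maximal ideal $\mathfrak{n}$ is isomorphic to $\omega_Q$. Hence $\Hom(\mathfrak{n},\mathfrak{n})=Q$. If $Q$ were not regular, no map $\mathfrak{n}\to Q$ would be surjective, so $\Hom(\mathfrak{n},Q)=Q$. This contradicts $\mathrm{Ext}^1(Q/\mathfrak{n},Q)\neq0$, and the claim follows. As $S'$ is now a Cartier divisor smooth over $T$, also $W'$ is smooth over $T$ along $S'$.

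We have found two smooth branches of the index-one stack of $W$, and their copies of $\fE\times T$ are identified by the gluing. In the henselization at any point, these two branches can meet further branches only in codimension at least two. An $S_2$ local scheme is connected in codimension one, so there are no further branches. The transversal union of the two maps to the index-one stack by a finite morphism which is an isomorphism in codimension one. By the $S_2$ property, it is an isomorphism.
\end{proof}

So near a tail the index-one stack of $X$ is a union $\fY\cup\fZ$ with normal crossings along $\fE$. Since $\omega_\fE=\cO(1)$, condition (b) says exactly that $\fE$ has normal bundle $\cO(-1)$ in $\fZ$.

\subsection{The local model}

Let $u\in\fm$. For $e\geq0$, let $G_e\in\Lambda[y]$ be homogeneous of weight $e$, and assume that $\sum_{e\leq d}w^{d-e}G_e$ reduces modulo $\fm$ to some $f_\tau$ with $\tau\neq0$. Let $z$ have degree $-1$. The degree zero part of $P=\Lambda[y,z,w]/(zw-u)$ is the polynomial ring $\Lambda[x]$, where $x_i=z^{a_i}y_i$. Define
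\begin{equation}\label{eq:model}
G=\sum_{e\leq d}w^{d-e}G_e(y)+\sum_{e>d}z^{e-d}G_e(y),\qquad
F=z^dG=\sum_{e\leq d}u^{d-e}G_e(x)+\sum_{e>d}G_e(x).
\end{equation}
The graded ring $B=(P\otimes_{\Lambda[x]}\Lambda[[x]])/(G)$ has $B_0=\Lambda[[x]]/(F)$. The \emph{local model} attached to $(u,G)$ is the projective morphism
\[
\pi\colon\widetilde V=\big(\Spec B\setminus V(y,w)\big)/\Gm\longrightarrow V=\Spec B_0 .
\]

\begin{lemma}\label{lem:model}
\leavevmode
\begin{enumerate}
\item $\widetilde V$ and the sheaves $\omega^{[m]}_{\widetilde V/\Lambda}$ are flat over $\Lambda$, and these sheaves commute with base change. After any base change, $\pi_*\cO_{\widetilde V}=\cO_V$.
\item $\pi$ is an isomorphism outside $V(x,u)$.
\item Over a point of $\Spec\Lambda$ where $u=0$, the origin of the fiber of $V$ is of type $\Sigma$. The fiber of $\widetilde V$ is the union of its weighted blow up and a tail of type $\Sigma$, which is contracted by $\pi$.
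\end{enumerate}
\end{lemma}

\begin{proof}
The ring $B$ is a flat complete intersection over $\Lambda$. By (T1), the dualizing sheaf of the quotient stack is $\cO(1)$. Nontrivial stabilizers occur only in $V(z,w)$, and only in codimension at least two in each fiber. So $\omega^{[m]}$ is the pushforward of $\cO(m)$, which is flat and commutes with base change. The fibers of $\Spec B$ are Cohen--Macaulay and $V(y,w)$ has codimension at least $n\geq2$ in them. This gives the assertion on $\pi_*\cO$.

Where $u$ or some $x_i$ is invertible, so is $z$, and then $B=B_0[z^{\pm1}]$. This proves (2).

Where $u=0$, the fiber is $V(z)\cup V(w)$. By Lemma~\ref{lem:normalform}(1), the pair $(V(z),V(z,w))$ is isomorphic to some $(Y_{\tilde\tau},E)$, and $G_d$ is equivalent to $f$. We have $\tilde\tau\neq0$ because one of its coordinates is a unit of $\Lambda$. The component $V(w)$ is the weighted blow up, and \eqref{eq:discrepancy} gives condition (b).
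\end{proof}

Suppose that $\cX$ is proper and flat over $\Lambda$, and that $\widehat\cO_{\cX,p}\cong\Lambda[[x]]/(F)$ at a closed point $p$. Then $V(x,u)$ is finite over $\Lambda$, so it is a closed subscheme of $\cX$. By (2) and formal gluing, there is a projective morphism $\widetilde\cX\to\cX$ which is the local model over $\widehat\cO_{\cX,p}$ and an isomorphism outside $V(x,u)$. We say that $\widetilde\cX$ is obtained by \emph{inserting} the local model. For $\Lambda=\C$, this replaces a point of type $\Sigma$ by any prescribed tail $Y_\tau$.

\subsection{Deformations of a tail}\label{sec:formal}

\begin{proposition}\label{prop:formal}
Let $\cX\to\Spec\Lambda$ be a Koll\'ar family whose closed fiber has a tail $Y$ of type $\Sigma$. Then the formal completion of $\cX$ along $Y$ is isomorphic to the completion of a local model along the tail of its closed fiber.
\end{proposition}

\begin{proof}
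Let $\fX$ be the completion of the index-one stack along $\fY$, and let $\fX_0$ be its closed fiber.

\emph{Step 1: the sections $z$ and $w$.} Glue $\cO_\fY(\fE)$ and $\cO_\fZ(-\fE)$ along $\fE$ to a line bundle $L$ on $\fX_0$. The canonical sections, extended by zero, give $w\in H^0(L)$ cutting out $\fZ$ and $z\in H^0(L^{-1})$ cutting out $\fY$. We lift $(L,z,w)$ to $\fX$ in such a way that $zw=u$ for some $u\in\fm$. The argument is of the kind used for $d$-semistable varieties in \cite{Fri83,KN94}.

It suffices to lift across an extension of Artinian quotients of $\Lambda$ with kernel $\C\epsilon$. Choose a lift $u$ of the constant, and lifts $z_\alpha,w_\alpha$ on the charts of an \'etale cover trivializing $L$. If $g$ is a lift of a transition function, then
\[
z_\alpha w_\alpha=u+\epsilon h_\alpha,\qquad z_\beta=g^{-1}z_\alpha+\epsilon p,\qquad w_\beta=gw_\alpha+\epsilon q .
\]
So the restrictions $h_\alpha|_\fE$ glue to a function on $\fE$, which is constant. We absorb this constant into $u$. Then $h_\alpha\in(z,w)$, and we can correct the lifts so that $z_\alpha w_\alpha=u$.

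Now $gpw+g^{-1}qz=0$ on $\fX_0$, which forces $p\in(z)$ and $q\in(w)$. Hence
\[
z_\beta=g^{-1}(1+\epsilon p')z_\alpha,\qquad w_\beta=g(1+\epsilon q')w_\alpha
\]
for unique local functions $p'$ on $\fZ$ and $q'$ on $\fY$. The functions $(p'+q')|_\fE$ are independent of $g$ and form a cocycle. Since $H^1(\cO_\fE)=0$, we can make them vanish by multiplying the $z_\alpha$ by units congruent to $1$ modulo $\epsilon$. This does not change $z_\alpha w_\alpha$. As $\cO_{\fX_0}=\cO_\fY\times_{\cO_\fE}\cO_\fZ$, there is then a unique choice of $g$ with $p'=q'=0$. By uniqueness, these choices satisfy the cocycle condition. They define the required lift.

\emph{Step 2: the sections $y_i$.} On $\fX_0$, filter $L^m$ by powers of $z$. The graded pieces are
\begin{equation}\label{eq:pieces}
\cO_\fY(m)\qquad\text{and}\qquad z^j\,\cO_\fE(m+j),\quad j\geq1 .
\end{equation}
We have $H^1(\cO_\fY(m))=0$ because $\fY$ is a weighted hypersurface of dimension at least two. Together with \eqref{eq:vanishing}, this gives $H^1(\fX_0,L^m)=0$ for $m\geq1$, and shows that sections of $\cO_\fY(m)$ lift to $\fX_0$. By flatness they lift to $\fX$. We lift the coordinates of $\fY$ to sections $y_i\in H^0(\fX,L^{a_i})$.

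\emph{Step 3: the equation.} The sections of the sheaves \eqref{eq:pieces} are spanned by monomials $y^\nu w^j$ and $y^\nu z^j$. By successive approximation, first in $z$ and then in $\fm$, every section of $L^d$ on $\fX$ is a convergent series in such monomials. The section $f_\tau(y,w)$ vanishes on $\fY$. So it equals a series in which every term is divisible by $z$ or has coefficient in $\fm$. This is a relation $G=0$ of the form \eqref{eq:model}.

The data $(L,y,z,w)$ define a morphism from $\fX$ to the completed quotient stack of the local model $(u,G)$. On closed fibers it identifies the graded pieces \eqref{eq:pieces} for $m=0$, so it is an isomorphism there. Both sides are flat over $\Lambda$, so it is an isomorphism. It remains to pass to coarse spaces.
\end{proof}

Take $\Lambda=\C$. By Artin's theorem that formal modifications are algebraizable \cite[Theorem~3.1]{Art70}, we obtain the following.

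\begin{corollary}\label{cor:contract}
A tail $Y\subseteq X$ of type $\Sigma$ can be contracted to a point of type $\Sigma$ on a proper algebraic space $\overline X$. The morphism $X\to\overline X$ is the insertion of a local model, and $Z\to\overline X$ is the weighted blow up.
\end{corollary}

\subsection{The stability condition}

From now on we fix an admissible sequence $\Sigma_1,\ldots,\Sigma_r$.

\begin{definition}\label{def:stable}
Let $X$ be a connected, proper, demi-normal algebraic space of pure dimension $n$. Let $D$ be a reduced divisor with $K_X+D$ $\Q$-Cartier, and let $0\leq k\leq r$. The pair $(X,D)$ is \emph{$k$-stable} if:
\begin{enumerate}
\item[(S1)] it is semi-log canonical away from finitely many points of $X\setminus D$, each of type $\Sigma_j$ for some $j\leq k$;
\item[(S2)] $K_{X'}+D+E'$ is ample, where $X'\to X$ is the weighted blow up of these points and $E'$ is its reduced exceptional divisor;
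\item[(S3)] it has no tail of type $\Sigma_j$ with $j\leq k$.
\end{enumerate}
If $D=0$, we say that $X$ is $k$-stable.
\end{definition}

Thus $0$-stable means stable. The divisor $D$ is used only in \S\,\ref{sec:DVR}. Condition (S2) is the counterpart of the exclusion of rational cuspidal tails from pseudostable curves.

\begin{remark}\label{rmk:ample}
Conditions (S1) and (S2) imply that $K_X+D$ is ample, so $X$ is projective. Indeed, by \eqref{eq:discrepancy} its pullback is $(K_{X'}+D+E')+E'$, which is trivial on $E'$. So the pullback is nef, and it is big on every subvariety not contained in $E'$. The Nakai--Moishezon criterion applies.
\end{remark}

\begin{lemma}\label{lem:tailstable}
For the type $\Sigma_k$, every pair $(Y_\tau,E)$ is $(k-1)$-stable.
\end{lemma}

\begin{proof}
Admissibility gives (S1), and (S3) holds because $Y_\tau$ is irreducible. Let $Y'$ and $E'$ be as in (S2). We may assume that $E'\neq0$. Then $K_{Y'}\sim-2E'$, and we must show that
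\[
H=K_{Y'}+E+E'\sim E-E'
\]
is ample. If it is not, then $H\leq0$ on some extremal ray of $\overline{NE}(Y')$. Since $E$ is nef and $E-\delta E'$ is ample for small $\delta>0$, the divisor $E'$ is positive on this ray. So the ray is negative for the log canonical pair $(Y',E')$, and it has a contraction $\varphi\colon Y'\to T$ by \cite[Theorem~1.1]{Fuj11}. The divisor $H$ is ample on $E$ and on $E'$, so $\varphi$ is finite on $E\cup E'$. Every contracted curve meets $E'$. It also meets $E$, which is ample on $Y_\tau$.

Suppose that $\varphi$ is birational. The non-klt locus of $(Y',E+E')$ is the disjoint union of $E$, $E'$, and a finite set. It meets a nontrivial fiber in a finite set with at least two points. As $-H$ is $\varphi$-nef and $\varphi$-big, this contradicts the connectedness theorem \cite[Theorem~17.4]{K92}.

So $\varphi$ is of fiber type. Its fibers are curves, since a larger fiber would meet $E$ in positive dimension. A general fiber $C$ is a smooth rational curve in the smooth locus of $Y'$. From $K_{Y'}\cdot C=-2$ we get $E'\cdot C=1$, and then $E\cdot C=1$. Hence $E'$ is irreducible, both $E$ and $E'$ map isomorphically to $T$, and $H\cdot C=0$.

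It follows that there is a rational $n$-form $\sigma$ for which $\mathrm{div}(\sigma)+E+E'$ is vertical. This divisor is numerically trivial over $T$, so it equals $\varphi^*\mathfrak{d}$ for a $\Q$-divisor $\mathfrak{d}$ on $T$. Taking residues along the two sections gives
\[
\mathrm{div}(\mathrm{Res}_E\,\sigma)+\Theta=\mathfrak{d}=\mathrm{div}(\mathrm{Res}_{E'}\,\sigma)+\Theta',
\]
where $\Theta'$ is the different on $E'$. Comparing fractional parts, we find $(E,\Theta)\cong(E',\Theta')$. So $Y_\tau$ has a point of type $\Sigma_k$, which contradicts admissibility.
\end{proof}

\begin{lemma}\label{lem:exchange}
Let $k\geq1$.
\begin{enumerate}
\item Replacing all points of type $\Sigma_k$ on a $k$-stable pair by tails gives a $(k-1)$-stable pair. Its tails of type $\Sigma_k$ are exactly the new components.
\item Contracting all tails of type $\Sigma_k$ on a $(k-1)$-stable variety gives a $k$-stable variety with the same value of $K^n$.
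\end{enumerate}
\end{lemma}

\begin{proof}
The gluing divisor of a tail is irreducible and ample on the tail, while its normal bundle on the other side is anti-ample. So the component adjacent to a tail is never a tail, and distinct tails are disjoint. By admissibility, a tail of type $\Sigma_j$ with $j\leq k$ contains no point of type $\Sigma_k$. Thus the operations in (1) and (2) neither create nor destroy any other tail of these types. This settles (S3).

Condition (S1) follows from admissibility and from the normal crossing structure along $\fE$. For (S2), let $\widetilde X\to X$ be the contraction. Then $\widetilde X'$ is the union of $X'$ and the blown up tails. The divisor in (S2) restricts to the corresponding divisor on each of these pieces, so Lemma~\ref{lem:tailstable} applies. Finally, let $v=(K_E+\Theta)^{n-1}$. Each tail contributes $v$ to $K_{\widetilde X}^n$, and by \eqref{eq:discrepancy} each weighted blow up subtracts $v$.
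\end{proof}

\section{One-parameter degenerations}\label{sec:DVR}

In this section $(\cX,\cD)$ is a one-parameter family with $\cD$ reduced.

\subsection{Replacement of the special fiber}

\begin{proposition}\label{prop:lift}
Assume that the special fiber of $(\cX,\cD)$ is $k$-stable, with $k\geq1$. After a base change, one can insert a local model at each point of type $\Sigma_k$ of $X_0$. The resulting family $\pi\colon\widetilde\cX\to\cX$ has $(k-1)$-stable special fiber.
\end{proposition}

\begin{proof}
Let $p$ be such a point, with equation $F_0=f+(\text{terms of weight}>d)$. By (T2), the Tjurina algebra of $F_0$ is spanned by the $m_j$ and by monomials of weight greater than $d$. By versality, $\widehat\cO_{\cX,p}\cong R[[x]]/(F)$, where
\[
F=f+\sum_{j=1}^Nt_jm_j+(\text{terms of weight}>d),\qquad t_j\in tR .
\]
If all $t_j$ vanish, we say that $p$ \emph{persists}. Then $F$ has the form \eqref{eq:model} with $u=0$ and any constant $\tau\neq0$. Otherwise, after a base change, $c=\min_j\ord(t_j)/k_j$ is a positive integer. Put $u=t^c$. Then $t_j=u^{k_j}\tau_j$ with $\tau\in R^N$ and $\tau(0)\neq0$, so $F$ again has the form \eqref{eq:model}. The last assertion is Lemma~\ref{lem:exchange}(1).
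\end{proof}

\begin{corollary}\label{cor:S12}
If the special fiber of $(\cX,\cD)$ is $k$-stable, then the generic fiber satisfies (S1) and (S2) for the same $k$. For $k\geq1$, its points of type $\Sigma_k$ are exactly those on the sections $x=0$ through the persistent points.
\end{corollary}

\begin{proof}
We use induction on $k$, starting from Theorem~\ref{thm:KSBA}(2). The generic fiber of $\widetilde\cX$ satisfies (S1) and (S2) for $k-1$. By Lemma~\ref{lem:model}, the generic fiber of $\cX$ is obtained from it by contracting one tail of type $\Sigma_k$ for each persistent point.
\end{proof}

\subsection{Uniqueness of the limit}

\begin{proposition}\label{prop:unique}
Let $(\cX_1,\cD_1)$ and $(\cX_2,\cD_2)$ have $k$-stable special fibers. Then every isomorphism $\phi$ of their generic fibers extends over $R$.
\end{proposition}

\begin{proof}
For $k=0$ this is Theorem~\ref{thm:KSBA}(2), and we use induction on $k$. The assertion can be checked after a base change, so we may form $\pi_i\colon\widetilde\cX_i\to\cX_i$ as in Proposition~\ref{prop:lift}.

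By Corollary~\ref{cor:S12}, $\phi$ matches the persistent points of the two families. It lifts to the weighted blow ups of the generic fibers, since these are canonical. For each matched pair of points, it induces an automorphism of $(E,\Theta)$ over $\C((t))$. This automorphism is constant, because the automorphism group is finite. After a graded change of the coordinates $x$ on $\cX_2$, we may assume that it is the identity. Choose the same $\tau$ at both points. The generic fibers of $\widetilde\cX_1$ and $\widetilde\cX_2$ are then glued from the same pieces in the same way, so $\phi$ lifts to an isomorphism between them.

By induction, this extends to $\widetilde\cX_1\cong\widetilde\cX_2$. The morphisms $\pi_1$ and $\pi_2$ have the same fibers. On the generic fiber this holds by construction. On the special fiber, both contract exactly the tails of type $\Sigma_k$, by Lemma~\ref{lem:exchange}(1). Since $\pi_{i*}\cO=\cO$, the isomorphism descends to $\cX_1\cong\cX_2$.
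\end{proof}

\subsection{Specialization of tails}

\begin{proposition}\label{prop:specialize}
Let $\cX$ be a one-parameter family with $(k-1)$-stable special fiber. Then every tail of type $\Sigma_k$ of the generic fiber specializes to a tail of type $\Sigma_k$ of $X_0$.
\end{proposition}

\begin{proof}
After a base change, the tail and its isomorphism with some $Y_\tau$ are defined over $\C((t))$. After rescaling $\tau$ and a further base change, $\tau\in R^N$ and $\tau(0)\neq0$. Let $\cY\subseteq\cX$ be the closure of the tail.

As $X_0$ is reduced, the conductor of $\cX$ has no vertical component. So the conductor on the normalization of $\cY$ is a single divisor $S_1$. The points where $X_0$ is not semi-log canonical are normal points of $\cX$, and hence avoid the image of $S_1$. By Theorem~\ref{thm:KSBA}(3) and Remark~\ref{rmk:ample}, the normalization of $S_1$ with the different is a family of stable pairs. Its generic fiber is $(E,\Theta)$, so it is the constant family by Theorem~\ref{thm:KSBA}(2).

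Now Lemma~\ref{lem:gluing} applies. Near $S_1$, the index-one stack of $\cX$ has two branches, smooth over $R$, meeting transversally along $\fE\times\Spec R$. On the branch not belonging to $\cY$, the normal bundle is $\cO(-1)$ over the generic point. So it is also $\cO(-1)$ over the closed point. This is condition (b) of Definition~\ref{def:tail}.

Away from $S_1$, the scheme $\cY$ is open in $\cX$. Therefore $(\cY,S_1)$ is a one-parameter family, and its special fiber inherits (S1) and (S2) for $k-1$ from $X_0$. It also satisfies (S3), because a tail disjoint from $S_1$ would be a tail of $X_0$. On the other hand, the hypersurface $V(f_\tau)$ over $R$, with the divisor $V(w)$, has the same generic fiber. Its special fiber is $(k-1)$-stable by Lemma~\ref{lem:tailstable}. By Proposition~\ref{prop:unique}, the two families are isomorphic. This gives condition (a).
\end{proof}

\begin{corollary}\label{cor:generize}
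If the special fiber of a one-parameter family $\cX$ is $k$-stable, then so is the generic fiber.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:S12}, only (S3) remains. Use induction on $k$, and form $\pi\colon\widetilde\cX\to\cX$. Let $Y$ be a tail of type $\Sigma_j$, $j\leq k$, in the generic fiber of $\cX$. It contains no point of type $\Sigma_k$, so $\pi$ is an isomorphism near $Y$. The generic fiber of $\widetilde\cX$ is $(k-1)$-stable by induction, so $j=k$. By Proposition~\ref{prop:specialize}, $Y$ specializes in $\widetilde\cX$ to a tail of type $\Sigma_k$, which $\pi$ contracts. Then the closure of $Y$ in $\cX$ meets $X_0$ in a point, which is impossible.
\end{proof}

\section{The moduli stacks and their relation with the KSBA compactification}

Fix a value of $K^n$, and let $\cM_k$ be the stack of Koll\'ar families of $k$-stable varieties with this volume.

\subsection{Construction of the stacks}

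\begin{theorem}\label{thm:stack}
$\cM_k$ is a separated Deligne--Mumford stack, locally of finite type over $\C$. It is open in the stack $\mathcal{K}$ of all Koll\'ar families with ample canonical class.
\end{theorem}

\begin{proof}
The stack $\mathcal{K}$ is algebraic and locally of finite type, by the usual argument. It is the union over $m$ of the open substacks where $\omega^{[m]}$ is a very ample line bundle without higher cohomology. On a Hilbert scheme, flatness and base change for $\omega^{[1]},\ldots,\omega^{[m]}$ are represented by a locally closed decomposition \cite[Theorem~9.40]{Kol23}. The condition that $\omega^{[m]}\cong\cO(1)$ locally on the base is locally closed. One then restricts to complete embeddings and divides by the projective linear group.

In a family of finite type, $k$-stability is a constructible condition. To see this, stratify the base and pass to finite covers, so that the irreducible components, their intersections, the normalization, and a log resolution are formed fiberwise. The non-semi-log canonical locus is then also formed fiberwise. Being of type $\Sigma_j$ is a constructible condition on a finite jet, by finite determinacy. Ampleness in (S2) is open. Condition (a) of Definition~\ref{def:tail} asks for an isomorphism of polarized pairs with a member of a family of finite type. Condition (b) asks for normality, and for a sheaf to be invertible with trivial restriction. All these conditions are constructible.

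By Corollary~\ref{cor:generize}, the $k$-stable locus is stable under generization along arcs, so it is open. By Proposition~\ref{prop:unique}, $\cM_k$ is separated. The automorphism groups are then proper and linear, hence finite. As we are in characteristic zero, $\cM_k$ is Deligne--Mumford.
\end{proof}

\subsection{The contraction morphism}

\begin{theorem}\label{thm:contraction}
For $1\leq k\leq r$, contracting the tails of type $\Sigma_k$ defines a surjective morphism $c_k\colon\cM_{k-1}\to\cM_k$, and $\cM_k$ is proper. The morphism is an isomorphism over the varieties without points of type $\Sigma_k$. Its fiber over a variety with $s$ such points has dimension $s(N-1)$.
\end{theorem}

\begin{proof}
Let $\cX\in\cM_{k-1}(S)$ with $S$ noetherian. Call an $S$-morphism $\pi\colon\cX\to\overline\cX$ a \emph{contraction} if $\overline\cX\in\cM_k(S)$ and $\pi$ is, on every fiber, the contraction of all tails of type $\Sigma_k$. This notion is stable under base change. Both families are flat and $\pi_*\cO=\cO$ on each fiber. By induction on length and the theorem on formal functions, $\pi_*\cO_\cX=\cO_{\overline\cX}$. So a contraction is unique up to a unique isomorphism. It is therefore enough to construct one \'etale locally on a scheme $S$ of finite type.

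We first work over $\Lambda=\widehat\cO_{S,o}$, for a closed point $o$. Let $\pi\colon X\to\overline X$ be the contraction of the closed fiber, given by Corollary~\ref{cor:contract} and Lemma~\ref{lem:exchange}(2). Let $\cX_a$ be the restriction of $\cX$ to $\Lambda/\fm^{a+1}$. The obstruction to the surjectivity of $\pi_*\cO_{\cX_a}\to\pi_*\cO_{\cX_{a-1}}$ takes values in $R^1\pi_*\cO_X\otimes\fm^a/\fm^{a+1}$. This sheaf has finite length, so the obstruction can be computed on the completions along the tails. There it vanishes, by Proposition~\ref{prop:formal} and Lemma~\ref{lem:model}(1).

Hence the sheaves $\pi_*\cO_{\cX_a}$ define compatible flat deformations of $\overline X$. They are Koll\'ar families, since they are Gorenstein at the new points and agree with $\cX_a$ elsewhere. As $K_{\overline X}$ is ample, Grothendieck's existence theorem gives a morphism $\pi\colon\cX_\Lambda\to\overline\cX_\Lambda$. It is a local model over the completed local ring of each new point, and an isomorphism elsewhere. By Lemma~\ref{lem:model}, on every fiber it contracts some tails of type $\Sigma_k$ and nothing else. All fibers of $\overline\cX_\Lambda$ are $k$-stable by Theorem~\ref{thm:stack}. Since distinct tails are disjoint, no tail of type $\Sigma_k$ is left uncontracted. So $\pi$ is a contraction.

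The fiberwise condition defining a contraction is constructible. So $\pi$ descends to a contraction over an $S$-scheme of finite type through which $\Spec\Lambda\to S$ factors. Artin approximation \cite{Art69} then gives a contraction over an \'etale neighborhood of $o$. This defines $c_k$.

The morphism $c_k$ is surjective by Lemma~\ref{lem:exchange}(1), and it is the identity on families without tails of type $\Sigma_k$. Since $\cM_0$ is proper and $\cM_k$ is separated and locally of finite type, $\cM_k$ is proper by induction. A point of a fiber is obtained from the weighted blow up by attaching $s$ arbitrary tails, each in one of finitely many ways. By Lemma~\ref{lem:normalform}(2), the fiber has dimension $s\dim\PP(k_1,\ldots,k_N)=s(N-1)$.
\end{proof}

Together with Propositions~\ref{prop:fourteen} and \ref{prop:sylvester}, this completes the proof of Theorems~\ref{thm:main1} and \ref{thm:main2}.

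\section{The contracted boundary divisors}\label{sec:divisors}

\begin{proposition}\label{prop:divisor}
Let $X$ be $(k-1)$-stable with $s$ tails of type $\Sigma_k$, and let $p_1,\ldots,p_s$ be their images in $\overline X=c_k(X)$.
\begin{enumerate}
\item In the miniversal deformation of $X$, the locus of varieties with a tail of type $\Sigma_k$ is the zero set of a product $u_1\cdots u_s$, with one factor for each tail.
\item Suppose that the map from deformations of $\overline X$ in $\cM_k$ to deformations of the germs $(\overline X,p_i)$ is smooth. Then $\cM_{k-1}$ is smooth at $X$, and $u_1,\ldots,u_s$ are part of a system of coordinates.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) was seen in the proof of Theorem~\ref{thm:contraction}, with $u_i$ the parameter of the $i$th local model. The ideal $(u_i)$ is intrinsic, as it is the smoothing ideal of the node at the generic point of the $i$th gluing divisor.

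For (2), take a deformation of $X$ over an Artinian ring and a small extension of that ring. Lift the data $(u_i,G)$ of its local models arbitrarily. This lifts the induced deformations of the germs $(\overline X,p_i)$. By hypothesis, these lifts come from a lift of the deformation of $\overline X$. Inserting the local models lifts the deformation of $X$. So $\cM_{k-1}$ is smooth at $X$. Since the lifts of the $u_i$ were arbitrary, their differentials are independent.
\end{proof}

\begin{corollary}\label{cor:hypersurfaces}
Let $\mathcal{H}_k\subseteq\cM_k$ be the closure of the locus of smooth hypersurfaces of degree $e$ in $\PP^{n+1}$. If $e$ is large enough, then for every $1\leq k\leq r$ the birational morphism $\mathcal{H}_{k-1}\to\mathcal{H}_k$ contracts a divisor onto a locus of codimension $N$.
\end{corollary}

\begin{proof}
Let $\overline X$ have affine equation $f+h$, where $h$ is a general polynomial with terms of ordinary degrees between $d+1$ and $e$. The origin is of type $\Sigma_k$, and $\overline X$ is smooth elsewhere by Bertini's theorem. The divisor in (S2) is $(e-n-2)H-E$, where $H$ is the hyperplane class. For large $e$ it is the restriction of an ample divisor on the weighted blow up of $\PP^{n+1}$. So $\overline X$ is $k$-stable.

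All small deformations of $\overline X$ are hypersurfaces. Indeed, $H^1(\cO)=0$ and a multiple of $H$ is canonical, so $\cO(1)$ extends, and its sections extend because $H^1(\cO(1))=0$. For large $e$, polynomials of degree at most $e$ span the Tjurina algebra at the origin. So Proposition~\ref{prop:divisor}(2) applies at every point over $\overline X$. Over a neighborhood of $\overline X$, the stack $\cM_{k-1}$ is therefore smooth, contained in $\mathcal{H}_{k-1}$, and meets the locus of tails in a divisor. The fibers of $c_k$ on this divisor have dimension $N-1$.
\end{proof}

\begin{remark}
For surfaces with $K^2=1$, $p_g=2$, and $q=0$, a general point of each of the eight boundary divisors of \cite{GPSZ24} is the weighted blow up of a surface with one exceptional unimodal point, glued to a tail of the same type. The dimension count in \emph{loc.\ cit.} gives $29-\mu$ moduli for the first component. So $c_{14}\circ\cdots\circ c_1$ is defined on the whole KSBA compactification and contracts these eight $27$-dimensional divisors onto loci of dimension $29-\mu$.
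\end{remark}

\end{document}
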